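\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\mj}{{\bf 1}}
\newcommand{\SL}{{\rm SL}_2}
\newcommand{\sV}{{\bf sVec}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\stm}[2]{\medskip\noindent{\sc #1.}\quad{\it #2}\medskip}
\newcommand{\pf}{\noindent{\it Proof.}\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf Cobordisms and Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Cobordisms of dimensions one and two can be represented faithfully in matrices. We show that in higher dimensions this fails even when all representations are used together. There are two closed 3-manifolds with different fundamental groups on which every topological quantum field theory of characteristic zero takes the same value. Field theories are taken in Atiyah's sense, and are not assumed to be extended, semisimple or unitary. We also determine the invariants of the three-dimensional theories in which the sphere has a one-dimensional state space. They are Reshetikhin--Turaev invariants of categories that are modular over super vector spaces.
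\end{abstract}

\section{Introduction}

Do\v sen and Petri\'c proved in \cite{DP03} that the category of the free $\cal K$-adjunction, whose arrows are planar one-dimensional cobordisms, embeds in a category of matrices. Equality of diagrams can thus be tested by computing with Kronecker products. Their functor is the planar part of a one-dimensional topological quantum field theory ({\it field theory}, for short). Faithful field theories were afterwards obtained for all cobordisms of dimension one \cite{DP12,TO} and of dimension two \cite{GPT}. Related completeness theorems, in which a whole family of interpretations in matrices is used, are in \cite{HHP} and \cite{Se}.

Here we show that this series of results ends in dimension two.

\stm{Incompleteness Theorem}{For every $n\geq 3$ there are closed connected oriented $n$-manifolds $M$ and $M'$, with nonisomorphic fundamental groups, such that $Z(M)=Z(M')$ for every $n$-dimensional field theory $Z$ over a field of characteristic zero.}

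\noindent For $n=3$ one may take $M_1\#M_1$ and $M_2\#M_2$, where $M_1$ and $M_2$ are the torus bundles with monodromies
\[
\gamma_1=\begin{pmatrix}19&9\\2&1\end{pmatrix},\qquad
\gamma_2=\begin{pmatrix}19&1\\18&1\end{pmatrix}.
\]
Unitary field theories do not distinguish even $M_1$ from $M_2$. The separating power of such theories in dimension three is discussed in \cite{CFW}.

The closest earlier result is due to Funar \cite{F}. He found torus bundles that are not distinguished by the theories built from spherical fusion categories. His proof uses matrices that are conjugate modulo every integer, as in \cite{St}, and the congruence theorem of Ng and Schauenburg \cite{NS}. Theories built from categories assign data also to circles, and theories with such data are classified in \cite{BDSV}. A field theory in Atiyah's sense \cite{A} is defined only on closed surfaces and on cobordisms between them. It has an algebraic description \cite{J}, but no fusion category is given with it. We have to recover the missing structure from the axioms. (For limitations of field theories in higher dimensions, see \cite{R} and \cite{GR}.)

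A three-dimensional theory $Z$ over $\C$ will be called {\it simple} when $\dim Z(S^2)=1$. For these theories we prove two structure theorems.

\stm{Congruence Theorem}{If $Z$ is simple, then the kernel of the action of $\SL(\Z)$ on the state space of the torus is a congruence subgroup.}

\stm{Surgery Theorem}{If $Z$ is simple, then its values on closed 3-manifolds are the Reshetikhin--Turaev invariants of a ribbon fusion category that is modular over super vector spaces.}

\noindent The terms of the last theorem are explained in Section 11. Every unitary theory is a direct sum of simple ones \cite{Sa}, so its invariants of connected manifolds are finite sums of Reshetikhin--Turaev invariants.

Several of our tools come from elsewhere. The comparison of $n!$ with exponential growth is Deligne's argument for symmetric categories, which was carried over to braided categories by Etingof and Penneys \cite{EP}. The use of Galois automorphisms to change a slope is modelled on \cite{SZ} and \cite{NS}. The category of Section 10 is a universal construction in the manner of \cite{BHMV}, and in Section 11 we modularize it as in \cite{Br} and \cite{Mu}. The question about braid groups with which \cite{DP03} closes is not treated in this paper.

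Sections 2--5 contain the basic facts about the algebras of the sphere and the torus. Sections 6--9 prove the first two theorems. Sections 10 and 11, which do not depend on Sections 6--9, prove the third.

\medskip
\noindent{\sc Contents}
\begin{tabbing}
11. \hspace{1em}\=\kill
1. \> {\it Introduction}\\
2. \> {\it Field theories and insertions}\\
3. \> {\it The algebra of the sphere}\\
4. \> {\it The algebra of the torus}\\
5. \> {\it Dehn twists}\\
6. \> {\it Periodic maps}\\
7. \> {\it The action of $\SL(\Z)$}\\
8. \> {\it Two torus bundles}\\
9. \> {\it Manifolds that matrices do not distinguish}\\
10. \> {\it The ribbon category of a simple theory}\\
11. \> {\it The surgery formula}
\end{tabbing}

\section{Field theories and insertions}

Manifolds are smooth, compact and oriented, and $\overline W$ is $W$ with the opposite orientation. An {\it $n$-dimensional field theory} is a symmetric monoidal functor $Z$ from the category of $n$-dimensional cobordisms to the category of finite-dimensional vector spaces over a field. We use the following standard consequences of this definition (see \cite{A} and \cite{Tu}, Chapter III). The space $Z(\overline\Sigma)$ is dual to $Z(\Sigma)$. Every $n$-manifold $W$ gives a vector $Z(W)\in Z(\partial W)$, and gluing corresponds to contraction. The mapping class group of $\Sigma$ acts on $Z(\Sigma)$. Identifying the two ends of a cobordism from $\Sigma$ to $\Sigma$ corresponds to taking the trace.

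The cobordism category is equivalent to a countable category. So a theory of characteristic zero is defined over a countable field, which embeds in $\C$. Unless we say otherwise, $n$ is 3 and the field is $\C$.

Let $\T=S^1\times S^1$ be the boundary of $D^2\times S^1$. Its meridian is $m=(1,0)$ and its longitude is $l=(0,1)$. Since $F\mapsto Z(F\times S^1)$ is a two-dimensional theory, $A=Z(\T)$ is a commutative Frobenius algebra. Its unit is $Z(D^2\times S^1)$. Its counit $\varepsilon$ is given by the solid torus that caps $\T$ off with $m$ bounding a disc. If $h$ is the handle element of $A$ and $\Sigma_g$ is the closed surface of genus $g$, then $\dim Z(\Sigma_g)=Z(\Sigma_g\times S^1)=\varepsilon(h^g)$. Hence there is a constant $C$ such that
\begin{equation}\label{growth}
\dim Z(\Sigma_g)\leq C^{g+1}\quad\mbox{for all }g.
\end{equation}

Let $\rho$ be the action of $\SL(\Z)$ on $A$. A {\it slope} is a primitive vector $s\in\Z^2$, which we identify with an oriented curve on $\T$. Let $x_s\in A$ be the vector of the solid torus in which $s$ bounds a disc. Then $x_m=1$, $x_{-s}=x_s$ and $\rho(\gamma)x_s=x_{\gamma s}$.

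Let $c$ be an oriented framed knot in a 3-manifold, and let $a\in A$. To {\it insert $a$ along $c$} is to remove a neighbourhood $D^2\times S^1$ of $c$ and feed $a$ into the new boundary torus. Inserting $1$ changes nothing, and inserting $x_l$ is surgery along $c$. Inserting $a$ and $b$ along parallel copies of $c$ is the same as inserting $ab$ along $c$, because the two neighbourhoods lie in a larger one with complement (pair of pants)$\,\times\,S^1$.

A curve on a surface is always framed by that surface. For a curve $c$ on a closed surface $\Sigma$, insertion along $c$ in the cylinder over $\Sigma$ gives an operator $a_c$ on $Z(\Sigma)$. We have $(ab)_c=a_cb_c$. Operators on disjoint curves commute, and a mapping class $f$ conjugates $a_c$ into $a_{f(c)}$. On the torus, $a_l$ is multiplication by $a$, and
\[
\rho(\gamma)\,a_s\,\rho(\gamma)^{-1}=a_{\gamma s}.
\]
The Dehn twist $(p,q)\mapsto(p,q+p)$ along $l$ is produced by a surgery along $l$. So it acts as multiplication by $\theta=x_{(1,1)}$, and $x_{(1,k)}=\theta^k$.

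\section{The algebra of the sphere}

The space $B=Z(S^2)$ is a commutative Frobenius algebra too, with counit $\varepsilon_B$ given by the ball. Its elements can be inserted at points. The result depends only on the connected component of the point, and insertions in the same component multiply. For $M$ closed and connected, let $y_M\in B$ be the vector of $M$ with a ball removed. Then $y_{M\#M'}=y_My_{M'}$ and $Z(M)=\varepsilon_B(y_M)$.

We recall the decomposition of \cite{Sa}. For a primitive idempotent $b$ of $B$, insert $b$ in every component of every cobordism, and replace every $Z(\Sigma)$ by the image of the resulting operator of the cylinder. This gives a field theory $Z_b$ in which $Z_b(S^2)=bB$ is a local algebra. For $M$ closed and connected, $Z(M)=\sum_bZ_b(M)$.

If $Z$ is simple, then $Z(S^3)=\varepsilon_B(1)\neq0$ and $Z(S^2\times S^1)=\varepsilon(1)=1$. Moreover,
\begin{equation}\label{sum}
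Z(M\#M')=Z(M)Z(M')/Z(S^3),
\end{equation}
and this remains true when $M$ and $M'$ carry insertions. The summands that are not simple are dealt with by the following lemma.

\stm{Vanishing Lemma}{Suppose $B$ is local and $\dim B>1$. Then $Z$ vanishes on every connected sum in which at least two summands are surface bundles over the circle.}

\pf Let $M$ be the mapping torus of $f$ on a connected surface $\Sigma$, and let $x$ be in the maximal ideal $J$ of $B$. The operator of $x$ on $Z(\Sigma)$ is nilpotent and commutes with $Z(f)$. So $\varepsilon_B(y_Mx)=\tr(xZ(f))=0$. As $J$ is an ideal and the Frobenius form is nondegenerate, $y_MJ=0$. As $J\neq0$, the element $y_M$ is not invertible, and so $y_M\in J$. The product of two such elements is therefore zero. \qed

\section{The algebra of the torus}

\stm{Semisimplicity Lemma}{If $Z$ is simple, then $A$ is semisimple.}

\pf Suppose not. The last nonzero power of the radical of $A$ is an ideal with square zero, and $\varepsilon$ does not vanish on it. So there is $z\in A$ with $z^2=0$ and $\varepsilon(z)\neq0$.

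Fix points $P_1,\ldots,P_n,Q_1,\ldots,Q_n$ on the boundary of a 3-ball. For every permutation $\sigma$ of $\{1,\ldots,n\}$ choose a trivial tangle $t_\sigma$ in the ball whose $i$-th arc runs from $P_i$ to $Q_{\sigma(i)}$. Take the exterior of $t_\sigma$ and its mirror image, and glue them along the $n$ annuli that surround the arcs. Call the result $U_\sigma$. Its boundary is the double of a sphere with $2n$ holes, which is a surface $\Sigma$ of genus $2n-1$ independent of $\sigma$. Let $u_\sigma\in Z(\Sigma)$ be the vector of $U_\sigma$ with $z$ inserted along the core of each of the $n$ annuli. These cores are oriented as meridians of the arcs.

Pair $u_\sigma$ with the covector $Z(\overline U_\pi)$. The closed manifold obtained is the double of the exterior of the link formed by $t_\sigma$ and the mirror image of $t_\pi$.

If $\sigma\neq\pi$, then some component of this link contains two arcs of $t_\sigma$, running in the same direction. Their meridians are parallel curves on the same torus. Since $z^2=0$, the pairing is zero.

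If $\sigma=\pi$, then the link is trivial and has $n$ components. The double of its exterior is a connected sum of $2n-1$ copies of $S^2\times S^1$, and in $n$ of them $z$ is inserted along $\{{\rm pt}\}\times S^1$. By (\ref{sum}), the pairing is $\varepsilon(z)^nZ(S^3)^{2-2n}\neq0$.

So the $n!$ vectors $u_\sigma$ are linearly independent. For large $n$ this contradicts (\ref{growth}). \qed

We fix some notation for a simple theory. Let $e_1,\ldots,e_r$ be the primitive idempotents of $A$, and choose $\lambda_j\neq 0$ with $\lambda_j^2=\varepsilon(e_j)$. For every slope $s$, the operators $(e_j)_s$ are projectors of rank one whose sum is the identity. Let $\delta\in\SL(\Z)$ send $l$ to $m$ and $m$ to $-l$, and put
\[
w_j=\rho(\delta)e_j/\lambda_j .
\]
The vector $w_j$ spans the image of $(e_j)_m$. Applying $\rho(\delta)$ to $1=\sum_je_j$ we obtain
\begin{equation}\label{kirby}
x_l=\sum_j\lambda_jw_j .
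\end{equation}

A meridian of a solid torus lies in a ball, and $\dim B=1$. Hence $1$ is an eigenvector, and $\varepsilon$ an eigencovector, of every operator $a_m$. Since $\varepsilon(1)=1$, we may choose the numbering so that
\begin{equation}\label{vac}
1\in\C w_1,\qquad \varepsilon(w_j)=0\ \mbox{ for }j\neq1 .
\end{equation}

\section{Dehn twists}

The argument of the next lemma is well known (cf.\ \cite{Bri}).

\stm{Twist Lemma}{Let $Z$ be a three-dimensional theory over any field, and let $\tau$ be the Dehn twist along a nonseparating curve $c$ of $\Sigma_4$. The eigenvalues of $Z(\tau)$ are roots of unity.}

\pf We may extend the field to its algebraic closure. Cutting $\Sigma_4$ along $c$ gives a surface of genus 3, whose mapping class group is perfect (\cite{FM}, Section 5.1). The image of this group in the mapping class group of $\Sigma_4$ contains $\tau$ and commutes with $\tau$. It therefore acts on every generalized eigenspace of $Z(\tau)$, and does so with determinant 1. If the eigenvalue is $t$ and the dimension of that space is $d$, then $t^d=1$. \qed

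\stm{Finite Order Lemma}{If $Z$ is simple, then $\theta^N=1$ for some $N\geq2$.}

\pf Attach three 1-handles to $\T\times[0,1]$, inside a disc of $\T\times\{1\}$ disjoint from $l$. This gives a map $A\to Z(\Sigma_4)$ that commutes with the twist along $l$. It is injective, because the handles can be cancelled by 2-handles. So the eigenvalues of multiplication by $\theta$ are roots of unity. As $A$ is semisimple, this operator is diagonalizable. \qed

\noindent By conjugation, the $N$-th power of every Dehn twist of $\T$ acts trivially on $A$. The same holds on any closed surface, where a twist along $c$ acts as $\theta_c^{\pm1}$.

\section{Periodic maps}

In this section and the next, $Z$ is simple and $\theta^N=1$ with $N\geq 2$. Let $K\subseteq\C$ be the field generated by the $N$-th roots of unity, the numbers $\varepsilon(e_j)$, and the entries of the matrices $\rho(\gamma)$ in the basis $e_1,\ldots,e_r$. This field is finitely generated, so the algebraic numbers in it form a number field. Call an odd prime $p$ {\it good} when it does not divide $N$ and the $p$-th cyclotomic polynomial is irreducible over $K$. All but finitely many primes are good.

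\stm{Remark}{Suppose a closed 3-manifold is cut by disjoint tori into Seifert manifolds with orientable bases, and some of the $e_j$ are inserted along essential curves on these tori. Then the value of $Z$ is in $K$.}

\noindent Indeed, the pieces can be cut further into solid tori and copies of (pair of pants)$\,\times\,S^1$. So the value is a contraction of the structure tensors of the Frobenius algebra $A$, of matrices $\rho(\gamma)$ and of projectors $(e_j)_s$. All of these have their entries in $K$.

Let $Y$ be a surface, possibly closed. An orientation-preserving diffeomorphism $\varphi$ of $Y$ will be called {\it $p$-periodic} when it is the identity near $\partial Y$, it preserves a collar of $\partial Y$, and $\varphi^p$ is the identity outside that collar. Take a family of disjoint oriented curves outside the collar, possibly empty, which is permuted by $\varphi$. Take also an idempotent $e_j$. Let $W_q$ be the mapping torus of $\varphi^q$, with $e_j$ inserted along all the curves of the family in one fibre. Put
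\[
v_q=Z(W_q)\in Z(\partial Y\times S^1).
\]

\stm{Rationality Lemma}{Let $p$ be a good prime and let $\varphi$ be $p$-periodic. If $q\equiv q'\pmod N$ and $p$ divides neither $q$ nor $q'$, then $v_q=v_{q'}$.}

\pf Let $d_1,\ldots,d_k$ be the oriented boundary curves of $Y$. For a sequence ${\bf i}=(i_1,\ldots,i_k)$, let $E_{\bf i}$ be the operator on $Z(\partial Y\times S^1)$ that inserts $e_{i_\nu}$ along $d_\nu$ for every $\nu$. The $E_{\bf i}$ are projectors of rank one whose sum is the identity.

Gluing two copies of $\partial Y\times S^1$ by the reflection of $S^1$ defines a nondegenerate bilinear form $\beta$ on this space. The reflection preserves the oriented curves $d_\nu$, so every $E_{\bf i}$ is self-adjoint for $\beta$. We can therefore choose a $\beta$-orthonormal basis $(u_{\bf i})$ with $u_{\bf i}$ in the image of $E_{\bf i}$. Fix $\bf i$, and let $f(q)$ be the coefficient of $u_{\bf i}$ in $v_q$.

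Let $\Sigma=Y\cup\overline Y$ be the double of $Y$. Let $\Phi$ and $\Psi$ be the operators on $Z(\Sigma)$ induced by $\varphi$ acting on $Y$ and on $\overline Y$ respectively. Let $V\subseteq Z(\Sigma)$ be the image of the projector that inserts $e_{i_\nu}$ along every $d_\nu$, and $e_j$ along every curve of our family in both halves. This projector commutes with $\Phi$ and $\Psi$.

Reversing the circle direction identifies the mapping torus of $\varphi^{-b}$ on $\overline Y$ with $W_b$, preserving the orientation and the insertions. Hence, for all integers $a$ and $b$,
\[
\tr(\Phi^a\Psi^{-b}|V)=\beta(E_{\bf i}v_a,v_b)=f(a)f(b).
\]
In particular $\dim V=f(0)^2$. If $f(0)=0$, then $V=0$, and taking $a=b$ shows that $f$ vanishes identically. Otherwise $f(a)=\tr(\Phi^a|V)/f(0)$. So it is enough to prove that $\tr(\Phi^q|V)=\tr(\Phi^{q'}|V)$.

The number $\tr(\Phi^q|V)$ is the value of $Z$ on a mapping torus with insertions. Cut this mapping torus along the tori swept out by the boundary of the collar and by the curves with insertions. The pieces are Seifert manifolds with orientable bases. By the Remark, $\tr(\Phi^q|V)\in K$.

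Next, $\varphi^p$ is a product of Dehn twists along the $d_\nu$, and so $\Phi^{pN}$ is the identity. Choose an integer $t$ with $t\equiv1\pmod N$ and $tq\equiv q'\pmod p$. Then $tq\equiv q'\pmod{pN}$. Let $\zeta$ be a primitive $p$-th root of unity. As $p$ is good, there is an automorphism $\sigma$ of $K(\zeta)$ over $K$ with $\sigma(\zeta)=\zeta^t$. It raises every $pN$-th root of unity to the power $t$. Therefore
\[
\tr(\Phi^{q'}|V)=\tr(\Phi^{tq}|V)=\sigma(\tr(\Phi^q|V))=\tr(\Phi^q|V).
\]
\qed

We will apply this to two periodic maps.

\stm{Slope Lemma}{Let $p$, $q$ and $q'$ be as in the Rationality Lemma. Then
\begin{itemize}
\item[$(i)$] for every $j$, the operator $(w_j)_{(p,q)}$ is a nonzero multiple of $(w_j)_{(p,q')}$;
\item[$(ii)$] $\varepsilon(x_{(p,q)}^{\,p}\,\theta^{-q})=\varepsilon(x_{(p,q')}^{\,p}\,\theta^{-q'})$.
\end{itemize}}

\pf $(i)$ Let $P$ be an annulus from which $p$ equally spaced discs along the middle circle have been removed. Let $\varphi$ rotate a middle band containing the holes through $2\pi/p$, the angle of rotation decreasing to zero towards the two ends of the annulus. The mapping torus $X_q$ of $\varphi^q$ on $P$ is $\T\times[0,1]$ minus a neighbourhood of a curve on the middle torus. We take $m$ in the direction of the mapping torus and $l$ along the annulus. With the appropriate sense of rotation, the curve has slope $(p,q)$. The boundaries of the $p$ holes are parallel meridians of this curve, and we orient them as such.

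Let $Y$ be the double of $P$ along the boundaries of the holes, with $\varphi$ acting on both halves. Insert $e_j$ along these $p$ curves. Then $W_q$ is $X_q$ glued to $\overline X_q$ along one torus, on which the operator $(e_j)_m$ is placed. This operator is the tensor product of $w_j$ and a nonzero covector. So
\[
v_q=(w_j)_{(p,q)}\otimes R_q,
\]
where $R_q$ is obtained by feeding that covector into $\overline X_q$.

Both $X_q$ and $\overline X_q$ are diffeomorphic to (pair of pants)$\,\times\,S^1$. Feeding a nonzero vector into one boundary torus of this manifold gives a nonzero tensor, because $A$ has a unit. So both factors of $v_q$ are nonzero, and $(i)$ follows from $v_q=v_{q'}$.

$(ii)$ Take the product of $S^1$ with a sphere with $p+1$ holes. Fill the first $p$ boundary tori along the slope $(p,q)$ and the last along $(1,-q)$. The value of $Z$ on this Seifert manifold is $\varepsilon(x_{(p,q)}^{\,p}\theta^{-q})$.

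There is a homomorphism from its first homology group onto $\Z$ that sends the Seifert fibre to $p$, the first $p$ boundary circles of the base to $-q$, and the last one to $pq$. So the manifold fibres over the circle with a horizontal surface $Y$ as fibre. This $Y$ is the $p$-fold cyclic cover of the sphere branched over $p$ points, with the same local monodromy at all of them. The monodromy of the fibration generates the group of deck transformations.

The surface $Y$ and this group do not depend on $q$. Thus the two sides of $(ii)$ are values of $Z$ on the mapping tori of $\varphi^k$ and $\varphi^{k'}$, for a generator $\varphi$ of the group and for $k$ and $k'$ prime to $p$. By adding a multiple of $p$ to $k'$ we may assume that $k\equiv k'\pmod N$. Now we apply the Rationality Lemma. \qed

\section{The action of $\SL(\Z)$}

Let $\Gamma$ be the group of matrices in $\SL(\Z)$ congruent to the identity modulo $N^2$. The following lemma implies the Congruence Theorem.

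\stm{Key Lemma}{The group $\Gamma$ acts trivially on $A$.}

\pf {\it Step 1. For every $\gamma\in\Gamma$, the operator $(w_j)_{\gamma m}$ is a nonzero multiple of $(w_j)_m$, and there is a good prime $p>r$ with $\varepsilon(x_{\gamma m}^{\,p})=1$.}

Write $\gamma m=(a,b)$, so that $a\equiv1$ and $b\equiv0$ modulo $N^2$. If $b=0$, then $a=1$ and the claim is clear. Suppose $b\neq0$. The moves
\[
(u,v)\mapsto(u\pm Nv,v),\qquad (u,v)\mapsto(u,v\pm Nu)
\]
are $N$-th powers of Dehn twists. So they change neither $x_s$ nor $(w_j)_s$.

Since $a$ is prime to $Nb$, Dirichlet's theorem gives a good prime $p>\max(r,|b|)$ with $p\equiv a\pmod{Nb}$. Then $p\equiv1\pmod{N^2}$. Our moves lead from $(a,b)$ to $(p,b)$. They also lead from $(p,N)$ to $(1,N)$, and from there to $m$. It remains to apply the Slope Lemma with $q=b$ and $q'=N$, noting that $\theta^b=\theta^N=1$ and $\varepsilon(1)=1$.

\smallskip
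{\it Step 2. Every $\gamma\in\Gamma$ fixes every $x_s$.}

Put $g=\rho(\gamma)$. By Step 1, conjugation by $g$ multiplies each $(w_j)_m$ by a nonzero scalar. Since $\Gamma$ is normal, the same is true with any slope in place of $m$.

For the slope $m$ this implies that $g$ normalizes the algebra of all operators $a_m$. So $g$ permutes the projectors $(e_j)_m$, and hence the lines $\C w_j$.

For the slope $l$ it gives $g(w_jy)=c_jw_jg(y)$ for all $y\in A$, with $c_j\neq0$. Let $\alpha$ be the linear map with $\alpha(w_j)=c_jw_j$, and let $u=g(1)=x_{\gamma m}$. Then
\begin{equation}\label{ga}
g(y)=\alpha(y)\,u\quad\mbox{for all }y\in A .
\end{equation}
So multiplication by $u$, which is $g\alpha^{-1}$, permutes the lines $\C w_j$. Let $\pi$ be the corresponding permutation of $\{1,\ldots,r\}$.

By (\ref{vac}), $u^p$ is on the line with index $\pi^p(1)$. Since $\varepsilon(u^p)=1$, this index is 1. As $p$ is a prime greater than $r$, it follows that $\pi(1)=1$. Thus $u$ is a scalar multiple $\mu\cdot 1$ of the unit, with $\mu^p=1$. The scalar $\mu$ is in $K$ and $p$ is good, so $\mu=1$. Hence $\Gamma$ fixes $x_m$, and by normality it fixes every $x_s$.

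\smallskip
{\it Step 3.} Now (\ref{ga}) says that $g=\alpha$, which is diagonal in the basis $(w_j)$. By Step 2 it fixes $x_l$, and by (\ref{kirby}) all the coordinates of $x_l$ in this basis are nonzero. So $g$ is the identity. \qed

\section{Two torus bundles}

Let $\gamma_1$, $\gamma_2$, $M_1$ and $M_2$ be as in the Introduction. Both matrices have characteristic polynomial $t^2-20t+1$. For a column $v$ with entries $x$ and $y$, put $q_i(v)=\det(v,\gamma_iv)$. Then
\[
q_1(x,y)=2x^2-18xy-9y^2,\qquad q_2(0,1)=-1 .
\]

\stm{Conjugacy Lemma}{For every $k\geq1$, the matrices $\gamma_1$ and $\gamma_2$ are conjugate in $\SL(\Z/k)$.}

\pf The congruence $q_1(v)\equiv-1$ has the solution $(0,1/3)$ modulo every integer prime to 3. Modulo a power of 3 it has a solution $(x,0)$, since $2x^2\equiv-1$ holds modulo 3 for $x=1$ and Hensel's lemma applies. So it has a solution $v_1$ modulo $k$. Let $v_2=(0,1)$. In the basis $(v_i,\gamma_iv_i)$, the matrix $\gamma_i$ is the companion matrix of $t^2-20t+1$. Both bases have determinant $-1$, and so the change of basis has determinant 1. \qed

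The {\it rank} of a group is the least number of its generators.

\stm{Rank Lemma}{The fundamental groups of $M_1$ and $M_2$ have ranks $3$ and $2$ respectively.}

\pf The group $\Z^2\rtimes_{\gamma_i}\Z$ is not cyclic and has three generators. If it has two generators, then by Nielsen transformations we may suppose that one of them is some $v\in\Z^2$ and the other maps to $1\in\Z$. Such a pair generates the group iff the vectors $\gamma_i^kv$ span $\Z^2$. By the Cayley--Hamilton theorem this happens iff $q_i(v)=\pm1$. So the rank is 2 for $i=2$, and we have to show that $q_1$ does not take the values $\pm1$.

Reduction modulo 3 excludes the value $1$. If $q_1(x,y)=-1$, then $u=2x-9y$ satisfies $u^2-99y^2=-2$. Take a solution of this equation with $u,y>0$ and $y$ least. Then $9y<u<10y$. So $(|10u-99y|,\,10y-u)$ is a positive solution with a smaller second entry, which is a contradiction. \qed

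\section{Manifolds that matrices do not distinguish}

\stm{Bundle Lemma}{If $Z(S^2)$ is a semisimple algebra, and in particular if $Z$ is unitary, then $Z(M_1)=Z(M_2)$.}

\pf All the summands $Z_b$ of Section 3 are simple, so we may assume that $Z$ is simple. Then $Z(M_i)=\tr\rho(\gamma_i)$. By the Key Lemma, $\rho$ factors through $\SL(\Z/N^2)$, where $\gamma_1$ and $\gamma_2$ are conjugate. \qed

\noindent{\it Proof of the Incompleteness Theorem.}\quad Fix $k\geq2$. For $0\leq i\leq k$, let $M^{(i)}$ be the connected sum of $i$ copies of $M_1$ and $k-i$ copies of $M_2$. By the Rank Lemma and Grushko's theorem, the fundamental group of $M^{(i)}$ has rank $2k+i$. So these $k+1$ groups are pairwise nonisomorphic.

Let $Z$ be any three-dimensional theory of characteristic zero. As explained in Section 2, we may take the field to be $\C$. We have $Z(M^{(i)})=\sum_bZ_b(M^{(i)})$. A summand that is not simple contributes zero, by the Vanishing Lemma. The contribution of a simple summand does not depend on $i$, by (\ref{sum}) and the Bundle Lemma. So $Z(M^{(i)})$ does not depend on $i$.

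For $n>3$ we take the manifolds $M^{(i)}\times S^{n-3}$. If $Z$ is an $n$-dimensional theory, then $W\mapsto Z(W\times S^{n-3})$ is a three-dimensional one, and so $Z$ has the same value on all of them. Their fundamental groups are still pairwise nonisomorphic. For $n=4$ this is because the free product $\pi_1(M^{(i)})$ has trivial centre, and is thus the quotient of $\pi_1(M^{(i)})\times\Z$ by its centre. \qed

We have in fact obtained arbitrarily large finite sets of manifolds that no theory of characteristic zero can tell apart. If the manifolds are allowed to depend on the theory, then the characteristic does not matter.

\stm{Corollary}{For $n\geq3$, no $n$-dimensional field theory over any field is a faithful functor.}

\pf Let $n=3$. By the Twist Lemma, $Z(\tau^k)$ is unipotent for some $k\geq1$, and so it has the same trace as the identity. The mapping tori of $\tau^k$ and of the identity have first Betti numbers 8 and 9. For $n>3$ we multiply them by $S^{n-3}$. \qed

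\noindent Together with \cite{TO} and \cite{GPT}, this shows that a faithful $n$-dimensional theory over $\C$ exists iff $n\leq2$.

\section{The ribbon category of a simple theory}

In the rest of the paper $Z$ is simple, and $D=1/Z(S^3)$. For an oriented framed link $L$ in $S^3$ whose components are coloured by elements of $A$, let $\langle L\rangle$ be $D$ times the value of $Z$ on $S^3$ with these insertions. By (\ref{sum}), this invariant is multiplicative on split unions. A component coloured by $x_l$ is a surgery component. So the bracket is invariant under isotopy in the surgered manifold, and in particular under sliding any strand over such a component.

The exterior of the 0-framed unknot gives the covector $\varepsilon\circ\rho(\delta)^{-1}$. Hence this unknot coloured by $w_j$ has bracket $d_j=D\lambda_j$. By (\ref{kirby}),
\begin{equation}\label{omega}
D\,x_l=\sum_jd_jw_j,\qquad \sum_jd_j^2=D^2\varepsilon(1)=D^2 .
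\end{equation}

Consider oriented framed tangles with components labelled by $1,\ldots,r$. We evaluate links by reading the label $j$ as the colour $w_j$.

\stm{Growth Lemma}{Fix $2n$ signed and labelled points on the equatorial sphere of $S^3$. The matrix $\langle x\cup y\rangle$, where $x$ and $y$ range over the tangles with these end points in the two complementary balls, has rank at most $C^{n+1}$.}

\pf Let $F$ be a surface, and insert $e_j$ along the $S^1$ direction in every component of $F\times S^1$. The two-dimensional theory of the algebra $\C e_j$ assigns to this the vector $\lambda_j^{\chi(F)}(e_j/\lambda_j)^{\otimes b}$, where $b$ is the number of boundary circles of $F$.

Suppose the boundary of $F$ is identified with some components of a link, all labelled by $j$. Replace the neighbourhoods of these components by $F\times S^1$, using $\delta$ on every boundary torus, so that the $S^1$ direction goes to the meridian. By the formula above, this has the same effect as colouring those components by $w_j$ and multiplying by $\lambda_j^{\chi(F)}$.

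We may assume that tangles with the given end points exist. Fix once and for all $n$ abstract intervals, each of which joins a positive point to a negative point with the same label. Let $n_j$ of them have label $j$. The arcs of a tangle $x$ together with these intervals form an abstract closed oriented 1-manifold. Let $F_x$ be a union of discs bounded by it, and let $k_j(x)$ be the number of discs with label $j$.

Let $U_x$ be the exterior of the arcs of $x$, with $F_x\times S^1$ attached along the annuli around these arcs. We insert the appropriate $e_j$ along the $S^1$ direction of every disc, and we keep the colours on the closed components of $x$. The boundary of $U_x$ is a sphere with $2n$ holes together with a tube over each of the fixed intervals. This is a surface of genus $n$ independent of $x$. We define $U_y$ in the same way in the other ball.

The discs of $F_x$ and $F_y$, glued along the fixed intervals, form an oriented surface. Its boundary consists of the components of $x\cup y$ that meet the sphere. Its part with label $j$ has Euler characteristic $k_j(x)+k_j(y)-n_j$. Therefore
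\[
Z(U_x\cup U_y)=D^{-1}\langle x\cup y\rangle\prod_j\lambda_j^{k_j(x)+k_j(y)-n_j}.
\]
After rescaling its rows and columns, our matrix is thus a matrix of pairings between $Z(\Sigma_n)$ and its dual. Now we apply (\ref{growth}). \qed

Take the ribbon category of labelled tangles (\cite{Tu}, Chapter I) and pass to $\C$-linear combinations of arrows. Set an arrow $f$ equal to zero when the closure of $gf$ has bracket zero for every $g$. These arrows form a tensor ideal. Finally, adjoin direct sums and images of idempotents. Call the result $\cal C$, and let $X_j$ be the object given by one positive point with label $j$.

The category $\cal C$ is a ribbon category with $\End(\mj)=\C$, and its trace pairings are nondegenerate. By the Growth Lemma, its spaces of arrows are finite-dimensional, and $\dim\End(Y^{\otimes n})$ grows at most exponentially in $n$ for every object $Y$.

An object is {\it transparent} when its double braiding with every object is the identity. Let $P_Y$ be the natural endomorphism of $Y$ given by a 0-framed loop around $Y$ coloured by $x_l/D$.

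\stm{Encircling Lemma}{The arrow $P_Y$ is an idempotent with transparent image, and it is the identity when $Y$ is transparent. Transparent objects have trivial twist. For every $Y$,
\begin{equation}\label{res}
{\rm id}_Y=\sum_jd_j\,({\rm id}_Y\otimes\tr_{X_j^*})(P_{Y\otimes X_j^*}),
\end{equation}
where the right-hand side contains the partial trace over $X_j^*$.}

\pf A strand that goes around $Y$ can be freed from $Y$ by sliding it over the loop of $P_Y$. So the image of $P_Y$ is transparent. A free loop coloured by $x_l/D$ has value $Z(S^2\times S^1)=1$. It follows that $P_Y^2=P_Y$, and that $P_Y$ is the identity on transparent objects.

A loop around $Y$ with framing $-1$ and colour $x_l$ acts as the twist of $Y$, by blowing down. If $Y$ is transparent, this loop can be pulled off, and then it has value $DZ(S^3)=1$.

By (\ref{omega}), the right-hand side of (\ref{res}) consists of $Y$ and two 0-framed surgery curves. The first of these is unlinked from $Y$, and the second goes around both $Y$ and the first. Slide the strands of $Y$ over the first curve to free them from the second. What remains beside $Y$ is a 0-framed Hopf link, and surgery on it gives $S^3$. \qed

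\stm{Trace Lemma}{Nilpotent endomorphisms in $\cal C$ have trace zero, and $\cal C$ is semisimple.}

\pf First let $f$ be a nilpotent endomorphism of a transparent object $T$, and suppose $\tr f\neq0$. Replacing $f$ by one of its powers, we may assume in addition that $\tr f^k=0$ for $k\geq2$. The symmetric group acts on $T^{\otimes n}$, and the twist of $T$ is trivial. So $\tr(\sigma\circ f^{\otimes n})$ is the product of the numbers $\tr f^k$ over the cycles of $\sigma$, where $k$ is the length of the cycle. This product is nonzero only for the identity permutation. Hence the $n!$ permutations are linearly independent in $\End(T^{\otimes n})$, which contradicts exponential growth.

Now let $f$ be a nilpotent endomorphism of any $Y$. By (\ref{res}),
\begin{equation}\label{trf}
\tr f=\sum_jd_j\tr\big(P_{Y\otimes X_j^*}\circ(f\otimes{\rm id})\big).
\end{equation}
Every trace on the right is the trace of a nilpotent endomorphism of a transparent object. So $\tr f=0$.

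It follows that the radical of $\End(Y)$ is in the kernel of the trace pairing, and is therefore zero. As idempotents split, $\cal C$ is semisimple. \qed

\section{The surgery formula}

The category $\cal C$ may have infinitely many simple objects. We reduce it to a fusion category by removing its transparent part.

Let $\sV$ be the symmetric category of finite-dimensional super vector spaces, with trivial twist. Its odd line $\Pi$ has dimension $-1$. A ribbon fusion category $\cal D$ is {\it modular over super vector spaces} when its transparent objects form a ribbon category equivalent to $\sV$. (Such categories are studied in \cite{L}.) Tensoring with $\Pi$ then divides the simple objects of $\cal D$ into pairs. Choose one object $S$ from each pair, and put
\[
\Omega=\sum_S\dim(S)\,S .
\]
The invariant $\langle L\rangle_{\cal D}$ of coloured links changes sign when a colour $S$ is replaced by $\Pi\otimes S$. So colouring by $\Omega$ does not depend on the choices.

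The precise statement of the Surgery Theorem is as follows. {\it There is such a category $\cal D$, with $\sum_S\dim(S)^2=D^2$, for which
\begin{equation}\label{RT}
Z(M_L)=D^{-k-1}\langle L(\Omega)\rangle_{\cal D}
\end{equation}
whenever $M_L$ is obtained by surgery on a framed link $L$ in $S^3$ with $k$ components.} Here $L(\Omega)$ is $L$ with all its components coloured by $\Omega$. When ${\cal D}={\cal M}\boxtimes\sV$ for a modular category $\cal M$, this is the usual Reshetikhin--Turaev formula for $\cal M$, with trivial anomaly (\cite{Tu}, Chapter II).

We use Deligne's theorem \cite{D} in the following form. Let $\cal E$ be a semisimple rigid symmetric tensor category over $\C$ with simple unit. If the length of $T^{\otimes n}$ grows at most exponentially for every $T$, then there is a symmetric tensor functor from $\cal E$ to $\sV$.

\medskip
\noindent{\it Proof of the Surgery Theorem.}\quad By Section 10, Deligne's theorem applies to the category $\cal E$ of transparent objects of $\cal C$. Put $\widetilde{\cal C}={\cal C}\boxtimes\sV$ and $\widetilde{\cal E}={\cal E}\boxtimes\sV$. Extend Deligne's functor to $\omega:\widetilde{\cal E}\to\sV$ by taking the identity on the second factor.

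Let $O$ be the ind-object of $\widetilde{\cal E}$ that represents $T\mapsto\Hom(\omega T,\mj)$. Since $\omega$ is a symmetric tensor functor, $O$ is a commutative algebra. It is transparent and has trivial twist. So the free modules $Y\otimes O$, for $Y$ in $\widetilde{\cal C}$, form a ribbon category under $\otimes_O$, and $Y\mapsto Y\otimes O$ is a ribbon functor. Let $\cal D$ be the idempotent completion of this category. We denote the image of $Y$ in $\cal D$ again by $Y$. The spaces
\[
\Hom_{\cal D}(Y,Y')=\Hom(Y'^*\otimes Y,O)
\]
are finite-dimensional. For $T$ and $T'$ in $\widetilde{\cal E}$ we have $\Hom_{\cal D}(T,T')=\Hom(\omega T,\omega T')$. Thus $\End_{\cal D}(\mj)=\C$, and every object of $\widetilde{\cal E}$ becomes in $\cal D$ a direct sum of copies of $\mj$ and $\Pi$. The functor from $\cal C$ to $\cal D$ preserves the values of links.

The encircling loop defines a natural endomorphism $P$ in $\cal D$ as well. Every object of $\cal D$ is a direct summand of an object from $\widetilde{\cal C}$. Hence $P$ is still idempotent, its image is always a sum of copies of $\mj$ and $\Pi$, and (\ref{res}) and (\ref{trf}) hold in $\cal D$. Since $P$ is the identity on transparent objects, these are exactly the sums of copies of $\mj$ and $\Pi$.

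We check that $\cal D$ is semisimple. A nonzero arrow $\mj\to Y$ factors through the image of $P_Y$, and so it has a left inverse. By duality, all trace pairings of $\cal D$ are nondegenerate. By (\ref{trf}), the trace of a nilpotent endomorphism is a combination of supertraces of nilpotent matrices, and so it is zero. Semisimplicity follows as in the Trace Lemma.

Let $S$ be a simple object of $\cal D$. Let $m_j(S)$ be the multiplicity of $S$ in $X_j$ minus the multiplicity of $\Pi\otimes S$ in $X_j$. This is the trace of $P_{S\otimes X_j^*}$. So (\ref{trf}), with $f$ the identity, gives
\[
\dim(S)=\sum_jd_j\,m_j(S).
\]
The left-hand side is nonzero, as the trace pairing is nondegenerate. Hence $S$ or $\Pi\otimes S$ occurs in some $X_j$. So $\cal D$ is a fusion category, and it is modular over super vector spaces.

In evaluating links we may replace the colour $X_j$ by $\sum_Sm_j(S)S$, where $S$ ranges over the chosen representatives. By the last equation we may then replace $\sum_jd_jX_j$ by $\Omega$. By (\ref{omega}), colouring a component by $\Omega$ in $\cal D$ is therefore the same as inserting $Dx_l$ along it. For the 0-framed unknot this gives $\sum_S\dim(S)^2=D^2$. For an arbitrary $L$ it gives
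\[
\langle L(\Omega)\rangle_{\cal D}=D^k\langle L(x_l)\rangle=D^{k+1}Z(M_L),
\]
which is (\ref{RT}). \qed

The Surgery Theorem concerns the values of $Z$ on closed manifolds. Through mapping tori it also determines the characters of all the representations of mapping class groups given by $Z$. We do not claim an isomorphism of functors, and we do not know whether $\cal D$ can always be chosen of the form ${\cal M}\boxtimes\sV$.

The theories that are not sums of simple ones were needed above only through the Vanishing Lemma. Does there exist a three-dimensional field theory over $\C$ in which $Z(S^2)$ is not semisimple? If not, then every theory is a sum of simple ones, and the irreducible manifolds $M_1$ and $M_2$ themselves satisfy the Incompleteness Theorem.

\begin{thebibliography}{99}
\bibitem{A} M. Atiyah, Topological quantum field theories, {\it Publ. Math. IH\'ES} 68 (1988).
\bibitem{BDSV} B. Bartlett, C. L. Douglas, C. J. Schommer-Pries and J. Vicary, Modular categories as representations of the 3-dimensional bordism 2-category, preprint, 2015.
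\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, Topological quantum field theories derived from the Kauffman bracket, {\it Topology} 34 (1995).
\bibitem{Bri} M. R. Bridson, Semisimple actions of mapping class groups on CAT(0) spaces, in {\it Geometry of Riemann Surfaces}, Cambridge University Press, 2010.
\bibitem{Br} A. Brugui\`eres, Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3, {\it Math. Ann.} 316 (2000).
\bibitem{CFW} D. Calegari, M. H. Freedman and K. Walker, Positivity of the universal pairing in 3 dimensions, {\it J. Amer. Math. Soc.} 23 (2010).
\bibitem{D} P. Deligne, Cat\'egories tensorielles, {\it Mosc. Math. J.} 2 (2002).
\bibitem{DP03} K. Do\v sen and Z. Petri\'c, Self-adjunctions and matrices, {\it J. Pure Appl. Algebra} 184 (2003).
\bibitem{DP12} K. Do\v sen and Z. Petri\'c, Symmetric self-adjunctions and matrices, {\it Algebra Colloq.} 19 (2012).
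\bibitem{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in semisimple braided categories, preprint, 2024.
\bibitem{FM} B. Farb and D. Margalit, {\it A Primer on Mapping Class Groups}, Princeton University Press, 2012.
\bibitem{F} L. Funar, Torus bundles not distinguished by TQFT invariants, {\it Geom. Topol.} 17 (2013).
\bibitem{GPT} S. Gajovi\'c, Z. Petri\'c and S. Telebakovi\'c Oni\'c, A faithful 2-dimensional TQFT, {\it Homology Homotopy Appl.} 22 (2020).
\bibitem{GR} B. Gripaios and O. Randal-Williams, TQFTs do not detect the Milnor sphere, preprint, 2026.
\bibitem{HHP} M. Hasegawa, M. Hofmann and G. Plotkin, Finite dimensional vector spaces are complete for traced symmetric monoidal categories, in {\it Pillars of Computer Science}, Springer, 2008.
\bibitem{J} A. Juh\'asz, Defining and classifying TQFTs via surgery, {\it Quantum Topol.} 9 (2018).
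\bibitem{L} A. Lacabanne, Slightly degenerate categories and $\Z$-modular data, {\it Int. Math. Res. Not.} (2021).
\bibitem{Mu} M. M\"uger, Galois theory for braided tensor categories and the modular closure, {\it Adv. Math.} 150 (2000).
\bibitem{NS} S.-H. Ng and P. Schauenburg, Congruence subgroups and generalized Frobenius--Schur indicators, {\it Comm. Math. Phys.} 300 (2010).
\bibitem{R} D. Reutter, Semisimple four-dimensional topological field theories cannot detect exotic smooth structure, {\it J. Topol.} 16 (2023).
\bibitem{Sa} S. Sawin, Direct sum decompositions and indecomposable TQFTs, {\it J. Math. Phys.} 36 (1995).
\bibitem{Se} P. Selinger, Finite dimensional Hilbert spaces are complete for dagger compact closed categories, {\it Log. Methods Comput. Sci.} 8 (2012).
\bibitem{SZ} Y. Sommerh\"auser and Y. Zhu, Hopf algebras and congruence subgroups, {\it Mem. Amer. Math. Soc.} 219 (2012).
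\bibitem{St} P. F. Stebe, Conjugacy separability of groups of integer matrices, {\it Proc. Amer. Math. Soc.} 32 (1972).
\bibitem{TO} S. Telebakovi\'c Oni\'c, On the faithfulness of 1-dimensional topological quantum field theories, {\it Glas. Mat.} 55 (2020).
\bibitem{Tu} V. G. Turaev, {\it Quantum Invariants of Knots and 3-Manifolds}, de Gruyter, 1994.
\end{thebibliography}

\end{document}
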